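\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Prob{\mathbb{P}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cJ{\mathcal{J}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\newcommand{\ud}{\,\mathrm{d}}
\providecommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title{A continuous model for sparse rulers and difference bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the least size of a difference basis for an interval is given asymptotically by an extremal problem for measures. It follows that the sparsest complete ruler of length $N$ has $(1.56\ldots+o(1))\sqrt N$ marks, which disproves the conjectured optimality of Wichmann's constant $\sqrt3$. We also treat additive $2$-bases, and difference bases of cyclic groups.
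\end{abstract}
\maketitle

\section{Introduction}

A ruler can measure every whole distance up to its length even when nearly all of its marks are missing. For example, marks at $0,1,4,6$ suffice for length $6$. A set $A\subset\Z$ is a \emph{difference basis} for $[N]=\{1,\ldots,N\}$ if $A-A\supset[N]$, and it is a \emph{complete ruler} of length $N$ if in addition $A\subset[0,N]$. Let $\Delta(N)$ and $\Delta_0(N)$ be the least sizes of a difference basis and of a complete ruler respectively. The ratios $\Delta(N)/\sqrt N$ and $\Delta_0(N)/\sqrt N$ converge, by work of R\'edei and R\'enyi \cite{RR} and of Erd\H os and G\'al \cite{EG}, and finding the second limit is the \emph{sparse ruler problem} \cite[Problem 170]{Bloom}.

Leech \cite{Leech} showed that both limits are at least $1.5602\ldots$, and Bernshteyn and Tait \cite{BT} showed that this bound is not attained. The upper bounds have been much larger. For rulers, Wichmann \cite{Wich} obtained $\sqrt3=1.732\ldots$ in 1963, and this value has been conjectured to be the truth, with the support of extensive computations \cite{Pegg,Bloom}. For difference bases the best bound we know of is $\sqrt{2.6390}=1.624\ldots$, due to Georgiev, G\'omez-Serrano, Tao and Wagner \cite{GGTW}, improving on Golay \cite{Golay}.

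The problem is better understood when each distance must be measured many times. Adapting work of Cilleruelo, Ruzsa and Vinuesa \cite{CRV} on generalized Sidon sets, Kravitz \cite{Kravitz} related this case to an autocorrelation problem of Barnard and Steinerberger \cite{BS}.

\begin{theorem}[Kravitz]\label{kravitz}
Let $\tau$ be the infimum of $\norm f_1$ over all $f:\R\to[0,\infty)$ such that $\int f(x)f(x+t)\ud x\geq1$ for $t\in[0,1]$. Let $\eta_g(N)$ be the least size of a set of integers in which every element of $[N]$ occurs at least $g$ times as a difference. Then the lower and upper limits of $\eta_g(N)/\sqrt{gN}$ as $N\to\infty$ both tend to $\tau$ as $g\to\infty$.
\end{theorem}

Taking $g$ large makes fluctuations in the number of representations negligible. The purpose of this paper is to show that the continuous problem gives the right answer already for $g=1$.

We need a little notation. All measures are finite, non-negative Borel measures on $\R$. We write $\norm\mu$ for the total mass of $\mu$ and $\tilde\mu$ for its reflection in $0$, and we say that $\mu\geq c$ on an interval if $\mu$ dominates $c$ times Lebesgue measure there. By smoothing and rescaling,
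\[
\tau=\inf\{\norm\mu:\ \mu*\tilde\mu\geq1\text{ on }[0,1]\}.
\]
Let $\tau_0$ be the same infimum taken over measures supported in $[0,1]$. Our main result is as follows.

\begin{theorem}\label{main}
As $N\to\infty$ we have $\Delta_0(N)/\sqrt N\to\tau_0$ and $\Delta(N)/\sqrt N\to\tau$. Moreover
\[
1.560<\tau\leq\tau_0<1.567.
\]
\end{theorem}

Thus Wichmann's rulers are not asymptotically optimal, and both limits are determined to two decimal places. We do not obtain a closed form for either.

The method has two further consequences. The first concerns Rohrbach's problem \cite{Rohr}, \cite[Problem 791]{Bloom} of estimating the least size $\Sigma(N)$ of a set $A$ of non-negative integers with $A+A\supset\{0,\ldots,N\}$. Kohonen \cite{Koh}, improving on Mrose \cite{Mrose}, showed that $\liminf N/\Sigma(N)^2\geq85/294=0.2891\ldots$, and Yu \cite{Yu} showed that $\limsup N/\Sigma(N)^2\leq0.4585$. As far as we know, the existence of the limit has been open.

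\begin{theorem}\label{sums}
Let $\tau_+$ be the infimum of $\norm\mu$ over measures supported in $[0,1]$ with $\mu*\mu\geq2$ on $[0,1]$. Then $\Sigma(N)/\sqrt N\to\tau_+$, and $\tau_+\leq\sqrt{8/\pi}$. In particular $N/\Sigma(N)^2$ converges, to a limit that is at least $\pi/8=0.3926\ldots$.
\end{theorem}

The second concerns the groups $\Z_N=\Z/N\Z$. Singer \cite{Singer} proved that for each prime power $q$ there is a set of $q+1$ residues whose differences cover $\Z_{q^2+q+1}$. For general large $N$, Banakh and Gavrylkiv \cite{BG} obtained difference bases of $\Z_N$ of size at most $\frac2{\sqrt3}\sqrt N$. We show that the counting bound $\sqrt N$ is asymptotically correct for all moduli.

\begin{theorem}\label{cyclic}
The least size of a set $A\subset\Z_N$ with $A-A=\Z_N$ is $(1+o(1))\sqrt N$.
\end{theorem}

Our starting point is the argument by which Candela and Sisask \cite{CS} transferred a removal lemma from $\Z_p$ to the circle. They write the measure of the solutions in a union of equal arcs as a weighted sum of boundedly many shifted discrete counts, and then remove solutions for each shift separately. We use their formula to move Singer's sets through the circle to arbitrary large prime moduli, and we remove unwanted configurations shift by shift in the same way.

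The paper is organized as follows. In Section \ref{sec:matchings} this removal argument produces a graph whose vertices carry residues, and in which the edges with any given difference form an induced matching. In Section \ref{sec:progressions} we replace each vertex by a block of integers, in such a way that the differences between two adjacent blocks can be steered. Since the matchings are induced, the edges responsible for one residue class can then divide that class among themselves without disturbing any other edge. This is carried out in Section \ref{sec:proofs}, where the three theorems are proved. Section \ref{sec:remarks} contains some remarks.

\section{A decomposition into induced matchings}\label{sec:matchings}

To treat sums and differences together, we fix $\sigma\in\{1,-1\}$ and put $L(u,v)=u+\sigma v$. An \emph{oriented graph} is a set of ordered pairs of distinct vertices containing at most one of $(x,y)$ and $(y,x)$ for any $x,y$. The goal of this section is the following result.

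\begin{proposition}\label{matchings}
Let $\cP$ be a non-empty oriented graph on a finite set $\cC$, let $j:\cP\to\{0,1\}$, let $\alpha_C>0$ for $C\in\cC$, and let $0<\epsilon<1$. There are positive integers $M,g$ with the following property. For every $d\in\Z_M$ there exist a set $X=\bigsqcup_{C\in\cC}X_C$ with $|X_C|\leq(1+\epsilon)\alpha_C\sqrt{gM}$, a map $u:X\to\Z_M$, and sets of edges $\cE_s\subset\bigcup_{(C,C')\in\cP}X_C\times X_{C'}$ for $s\in\Z_M$, such that:
\begin{enumerate}[(i)]
\item for each $(C,C')\in\cP$, the set $\cE_s$ has at least $(1-\epsilon)\alpha_C\alpha_{C'}g$ edges $(x,y)$ in $X_C\times X_{C'}$, and all of them satisfy $L(u(x),u(y))=s+j(C,C')d$;
\item the edges of $\cE_s$ are pairwise vertex-disjoint, and if $U_s$ denotes the set of their ends, then no edge of $\cE_{s'}$ with $s'\neq s$ has both ends in $U_s$.
\end{enumerate}
\end{proposition}

That nearly complete graphs can be unions of large induced matchings was discovered by Alon, Moitra and Sudakov \cite{AMS}. We need a different construction because of the arithmetic condition in (i).

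\subsection{Changing the modulus}
For integers $p\geq m\geq3$ and $u\in\Z_p$, write $\bar u=\lfloor mu/p\rfloor\in\Z_m$. This records which of $m$ equal arcs of the circle contains $u/p$. We say that $(u,v)$ \emph{lies over} a set $\cR\subset\Z_m^2$ if $(\bar u,\bar v)\in\cR$. The next lemma is a two-variable form of the formula in \cite[Section 2]{CS}.

\begin{lemma}\label{carry}
Let $z\in\Z_p$, let $\lambda_1$ be the fractional part of $mz/p$, and let $\lambda_0=1-\lambda_1$. The number of pairs $(u,v)$ with $u-v=z$ that lie over $\cR$ is
\[
\sum_{i\in\{0,1\}}\big(\lambda_i\,p/m+O(1)\big)\,\big|\{(a,b)\in\cR:a-b=\bar z+i\}\big|.
\]
\end{lemma}

\begin{proof}
We have $\overline{v+z}=\bar v+\bar z+i$, where $i=0$ if the fractional part of $mv/p$ is less than $\lambda_0$, and $i=1$ otherwise. The $v$ with given values of $\bar v$ and $i$ are the integers in an interval of length $\lambda_ip/m$.
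\end{proof}

We shall apply this to a set with many differences and few sums. Such sets go back to Haight \cite{Haight}, and the power construction below is a standard device; see Ruzsa \cite{Ruzsa}.

\begin{lemma}\label{singer}
For $0<\eta<1/2$ there are an integer $m\geq\eta^{-2}$ with $\log m=O(\log^2(1/\eta))$ and a set $S\subset\Z_m$ such that $S-S=\Z_m$, $|S|^2\leq(1+\eta)m$ and $|S+S|\leq\eta m$.
\end{lemma}

\begin{proof}
Let $n$ be the least integer with $(3/4)^n\leq\eta$, let $q$ be a power of $2$ in $[2n/\eta,4n/\eta]$, and put $b=q^2+q+1$ and $m=b^n$. Let $S$ consist of the numbers whose $n$ digits in base $b$ lie in a fixed Singer set. Solving for one digit at a time gives $S-S=\Z_m$. Also $|S|^2=(q+1)^{2n}\leq(1+1/q)^nm\leq(1+\eta)m$, and since $q\geq4$ we have $|S+S|\leq\binom{q+2}2^n\leq(3b/4)^n\leq\eta m$.
\end{proof}

\subsection{Removing cross pairs}
We first prove a version of Proposition \ref{matchings} for a probability space. In the rest of this section, $o(1)$ refers to $k\to\infty$ and is uniform in all residues.

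\begin{lemma}\label{model}
For each large $k$ there is an integer $M\geq2^k$ with $\log M=O(k^9)$ for which the following holds. For every $d\in\Z_M$ there are a finite probability space $\Omega$, a map $u:\Omega\to\Z_M$ and a symmetric relation $\sim$ on $\Omega$ with these properties.
\begin{enumerate}[(a)]
\item For independent $\omega,\omega'\in\Omega$ and every $z\in\Z_M$, the event that $\omega\sim\omega'$ and $L(u(\omega),u(\omega'))=z$ has probability $(1+o(1))/M$. We call a pair conditioned on this event a \emph{$z$-sample}.
\item Let $z_1-z_2\in\{0,d,-d\}$, and take a $z_1$-sample and a $z_2$-sample independently. The probability that a member of the first is related to a member of the second is at most $4(2/3)^{\lfloor\sqrt k\rfloor}$.
\item $\Prob(u(\omega)=z)\leq M^{-3/4}$ for every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=k^{-6}$ and take $m,S$ from Lemma \ref{singer}. Let $\cR\subset S^2$ contain exactly one pair with each difference. Choose $s_*\in\Z_m\setminus S$, and form $\cR_*$ from $\cR$ by replacing the pair of difference $0$ with $(s_*,s_*)$. For a prime $p\geq m/\eta$ let $B=\{u\in\Z_p:\bar u\in S\cup\{s_*\}\}$. Then $|B|=(1+O(\eta))p/\sqrt m$, and $|B+B|=O(\eta p)$ because $\overline{u+v}-\bar u-\bar v\in\{0,1\}$. By Lemma \ref{carry}, for every $z\in\Z_p$ the proportion of pairs in $B^2$ that have difference $z$ and lie over $\cR$ is $(1+O(\eta))/p$. The same holds for $\cR_*$.

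We call the elements of $[k]$ \emph{labels}. A \emph{pattern} consists of two ordered pairs of labels, with all four labels distinct, a choice of a label $i$ from the first pair and $j$ from the second, and a shift $\kappa\in\{0,1,-1\}$. Given a pattern and $d\in\Z_p$, we shall define sets $\Omega_1,\ldots,\Omega_k\subset\Z_p$ and, for any two distinct labels, a set of \emph{allowed} pairs between the corresponding sets, so that the following hold.
\begin{enumerate}
\item[(A)] For all labels $l\neq l'$ and all $z$, the allowed pairs $(u,v)$ with $L(u,v)=z$ form a proportion $(1+O(\eta))/p$ of $\Omega_l\times\Omega_{l'}$.
\item[(B)] Let $z_1-z_2=\kappa d$. For the two pairs of labels in the pattern, choose allowed pairs with $L$-values $z_1$ and $z_2$ respectively, uniformly and independently. Then the elements labelled $i$ and $j$ form an allowed pair with probability at most $1/2$.
\end{enumerate}
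Unless otherwise specified, $\Omega_l=\Z_p$ and all pairs are allowed. Property (A) is clear if one of the two sets is $\Z_p$ and all pairs between them are allowed. Since $L(v,u)=\sigma L(u,v)$, it suffices to check (A) for one order of any two labels.

Rename the labels so that the pairs in the pattern are $(1,2)$ and $(3,4)$. The elements chosen in (B) then satisfy
\begin{equation}\label{quad}
u_1+\sigma u_2-u_3-\sigma u_4=\kappa d.
\end{equation}

Suppose first that $\sigma=1$, or that $(i,j)$ is $(1,4)$ or $(2,3)$. Let $i',j'$ be the other labels in the first and second pair. By \eqref{quad},
\[
u_i-\sigma u_j=\pm\kappa d-\sigma(u_{i'}-\sigma u_{j'}).
\]
Take $\Omega_{i'}=B$ and $\Omega_{j'}=-\sigma B$, and allow $(b,-\sigma b')$ exactly when $(b,b')$ lies over $\cR$. As $L(b,-\sigma b')=b-b'$, property (A) holds for $i',j'$. Between $\Omega_i$ and $\Omega_j$, remove the pairs $(u,v)$ with $u-\sigma v\in\{\kappa d,-\kappa d\}-\sigma(B+B)$. Then (B) holds with probability $0$. Given $L(u,v)=z$, the element $u-\sigma v=2u-z$ is uniform in $\Z_p$, so (A) holds for $i,j$.

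In the remaining case $\sigma=-1$ and $(i,j)$ is $(1,3)$ or $(2,4)$. Take $\Omega_1=B+\kappa d$ and $\Omega_2=\Omega_3=\Omega_4=B$, and write $b_1=u_1-\kappa d$ and $b_l=u_l$ for $l=2,3,4$. For $(l,l')=(1,2)$ or $(3,4)$, allow a pair exactly when $(b_l,b_{l'})$ lies over $\cR$. For the other four choices of $l<l'\leq4$ use $\cR_*$ instead. Again (A) holds. In (B), the pairs $(\bar b_1,\bar b_2)$ and $(\bar b_3,\bar b_4)$ are independent and identically distributed. They take at most two values, since they belong to $\cR$ and have difference $\bar z_2$ or $\bar z_2+1$. They therefore agree with probability at least $1/2$. When they do, $(\bar b_i,\bar b_j)=(s,s)$ for some $s\in S$, and this pair is not in $\cR_*$. This proves (B).

Next we combine the patterns, of which there are at most $12k^4$, using a different prime for each. A random element consists of a uniform label $l\in[k]$ together with, for each pattern, an independent uniform element of the corresponding $\Omega_l$. Its image under $u$ is given by the Chinese remainder theorem. Two elements are related if their labels differ and they form an allowed pair in every coordinate. We call this construction a \emph{round}.

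By (A), a round satisfies (a) with relative error $O(1/k)$, and the ordered pair of labels in a sample is uniform up to a factor $1+o(1)$. Two independent samples thus have four distinct labels with probability $1-O(1/k)$. Given the labels, the coordinates of a sample are independent. So if $z_1-z_2=\kappa d$, then (B) shows that a specified member of the first sample is related to a specified member of the second with probability at most $1/2+O(1/k)\leq2/3$.

Now take the product of $r=\lfloor\sqrt k\rfloor$ independent rounds, all primes being distinct, and relate two elements if they are related in every round. A sample in the product is a tuple of independent samples. This gives (a), with relative error $O(r/k)$, and (b). We have used $O(k^{9/2})$ primes, and by Bertrand's postulate we can choose the $n$th to be $O(2^nm/\eta)$. Their product $M_0$ then satisfies $M_0\geq2^k$ and $\log M_0=O(k^9)$.

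Finally, choose a prime $p_*\in[M_0^3,2M_0^3]$ and add an independent uniform coordinate in $\Z_{p_*}$, on which $\sim$ imposes no condition. This preserves (a) and (b), and gives (c) with $M=M_0p_*$. None of the primes depends on $d$.
\end{proof}

\subsection{Passing to a finite graph}
We use Talagrand's inequality in the following form \cite[Theorem 7.7.1]{AS}. Let $Y$ be a function of independent random variables that changes by at most $1$ when one variable is changed. Suppose that whenever $Y\geq b$, this is forced by the values of at most $2b$ of the variables. Then for $w>0$ we have
\begin{equation}\label{talagrand}
\Prob(Y\leq b-w)\,\Prob(Y\geq b)\leq\exp(-w^2/8b).
\end{equation}

\begin{proof}[Proof of Proposition \ref{matchings}]
Apply Lemma \ref{model} with $k$ large, and put $g=k^{10}$ and $|X_C|=\lceil\alpha_C\sqrt{gM}\rceil$. Choose independent elements $\omega_x\in\Omega$ for $x\in X$, and let $u(x)=u(\omega_x)$. Implied constants may depend on $\cP$, the $\alpha_C$ and $\epsilon$.

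Fix $s\in\Z_M$. For $(C,C')\in\cP$, call $(x,y)\in X_C\times X_{C'}$ a \emph{candidate of type} $(C,C')$ if $\omega_x\sim\omega_y$ and $L(u(x),u(y))=s+j(C,C')d$. Call a family of candidates \emph{clean} if they are vertex-disjoint and no end of one is related to an end of another.

By (a), the expected number of candidates of type $(C,C')$ is $(1+o(1))\alpha_C\alpha_{C'}g$. By (c), the expected number of pairs of distinct candidates with a common vertex is $O(g|X|M^{-3/4})=o(1)$. In particular the number of candidates of each type has variance $O(g)$. By (b), the expected number of pairs of disjoint candidates with related ends is $O(g^2(2/3)^{\sqrt k})=o(1)$. Hence, with probability at least $1/2$, the family of all candidates is clean and has at least $b_{C,C'}=\lceil(1-\epsilon/2)\alpha_C\alpha_{C'}g\rceil$ members of each type.

Let $Y$ be the largest size of a clean family with at most $b_{C,C'}$ members of each type, and let $b=\sum_{\cP}b_{C,C'}$. We have shown that $\Prob(Y\geq b)\geq1/2$. If one $\omega_x$ is changed, a clean family remains clean after deleting the edge through $x$, if there is one. Moreover, a clean family of size $b$ is certified by the variables at its $2b$ vertices. We may therefore apply \eqref{talagrand}, with $w=\frac\epsilon2g\min_{\cP}\alpha_C\alpha_{C'}$. For some constant $c>0$ this gives
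\[
\Prob(Y\leq b-w)\leq2\exp(-ck^{10})<1/M.
\]
So for some outcome we have $Y>b-w$ for every $s$. Let $\cE_s$ be a family attaining $Y$. Then (i) holds. If an edge of $\cE_{s'}$ has both ends in $U_s$, then these ends are related, so it is an edge of $\cE_s$, and (i) gives $s=s'$.
\end{proof}

\section{A family of progressions with adjustable residues}\label{sec:progressions}

Building bases out of a few long progressions is a classical idea \cite{Mrose,Koh}, and we arrange ours as lines in a product of two cyclic groups of nearly equal order, as Bevan, Erskine and Lewis do \cite{BEL}. The additional feature here is that the redundant representations along an edge can be used to prescribe residues attached to that edge alone.

\begin{lemma}\label{switch}
Let $\cE$ be an oriented graph on a finite set $X$, and let $K,M'$ be positive integers. For each edge $e$ and each end $x$ of $e$, let $\ell_{x,e}$ be either $1$ or a prime exceeding $|X|$, these primes being distinct. Suppose that $\ell_e:=\ell_{x,e}\ell_{y,e}\leq K^2$ for every $e=(x,y)$.

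Then there is a positive integer $W$ such that, for every large $q\equiv1\pmod W$, the number $Q=q(q+W)$ is coprime to $M'$ and there are sets $\Pi_x$ \textup{(}$x\in X$\textup{)} with the following properties. Each $\Pi_x$ consists of at most $Kq+O(1)$ pairs of integers $(a,\pi)$ with $|\pi|\leq2Q$. For every $e=(x,y)\in\cE$ and $z\in\Z_Q$, there is a family of pairs $\big((a_x,\pi_x),(a_y,\pi_y)\big)\in\Pi_x\times\Pi_y$ on which
\begin{enumerate}[(i)]
\item the integer $L(\pi_x,\pi_y)$ is constant, and congruent to $z$ modulo $Q$;
\item $a_x$ and $a_y$ are constant modulo $\ell_{e'}$ for every edge $e'\neq e$;
\item $(a_x\bmod\ell_{x,e},\ a_y\bmod\ell_{y,e})$ takes all $\ell_e$ possible values.
\end{enumerate}
The implied constant is independent of $q$.
\end{lemma}

\begin{proof}
Identify $X$ with $\{1,\ldots,|X|\}$. The $\ell_e$ are pairwise coprime, so we can choose distinct positive integers $t_x$ such that, modulo each $\ell_e$, we have $t_x\equiv0$ if $x$ is an end of $e$ and $t_x\equiv x$ otherwise. For $e=(x,y)$, the difference $t_x-t_y$ is divisible by $\ell_e$ and coprime to every other $\ell_{e'}$. Put
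\[
D=\prod_{(x,y)\in\cE}(t_x-t_y),\qquad D_e=D/(t_x-t_y).
\]
Then $D_e$ is coprime to $\ell_e$ and divisible by every other $\ell_{e'}$. Choose also integers $\gamma_x$ such that $\gamma_x\equiv1$ and $\gamma_y\equiv\sigma K\pmod{\ell_e}$ for every $e=(x,y)$. Let $W=|D|M'$, $q'=q+W$ and $\beta_x=q'+qt_x$. The numbers $q,q',W$ are pairwise coprime.

We claim that for each $e=(x,y)$, every $z\in\Z_Q$ can be written as
\begin{equation}\label{lines}
z\equiv L(\beta_xb_x,\beta_yb_y)\pmod Q,\qquad -c_0\leq b_x,b_y\leq q+c_0,
\end{equation}
with $c_0$ independent of $q$. Indeed, let $V=\left(\begin{smallmatrix}1&\sigma\\t_x&\sigma t_y\end{smallmatrix}\right)$, so that the right side of the congruence is $(q',q)Vb$ for the column vector $b=(b_x,b_y)^\top$. Since $\det V$ divides $W$, this defines a surjection $\Z^2\to\Z_Q$. Its kernel contains the columns of the integer matrix
\[
V^{-1}\begin{pmatrix}q&0\\0&q'\end{pmatrix}V
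=\begin{pmatrix}q&0\\0&q\end{pmatrix}+WV^{-1}\begin{pmatrix}0&0\\0&1\end{pmatrix}V.
\]
The last term does not depend on $q$. Reducing $b$ into the parallelogram spanned by these columns proves the claim.

Enlarge $c_0$ so that $c_0\geq2K|D|\max_x|\gamma_x|$. Let $\Pi_x$ be the set of pairs
\[
\Big(b+c,\ \ \beta_x(b+c)-Q\lfloor\beta_xb/Q\rfloor+qD\gamma_xm\Big),
\]
where $b,c,m$ are integers with $-c_0\leq b\leq q+c_0$, $|c|\leq c_0$ and $0\leq m<K$. The second entry lies within $O(q)$ of $[0,Q]$. The pair is determined by $m$, $b+c$ and $\lfloor\beta_xb/Q\rfloor$. The last of these is monotone in $b$ and takes $O(1)$ values, so $|\Pi_x|\leq K(q+O(1))$.

Given $e=(x,y)$ and $z$, fix $b_x,b_y$ as in \eqref{lines}. For each choice of $0\leq m_x,m_y<K$, put
\[
\xi=L(\gamma_xm_x,\gamma_ym_y),\qquad c_x=-D_e\xi,\qquad c_y=\sigma D_e\xi.
\]
These parameters define our family. We have
\[
L(\beta_xc_x,\beta_yc_y)=-D_e\xi\,q(t_x-t_y)=-L(qD\gamma_xm_x,qD\gamma_ym_y),
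\]
which gives (i). Property (ii) holds because $\ell_{e'}$ divides $D_e$. Finally, $\xi\equiv m_x+Km_y$ takes every value modulo $\ell_e$, and $D_e$ is invertible modulo $\ell_e$, which gives (iii).
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

All our upper bounds come from the following statement.

\begin{proposition}\label{transfer}
Let $f:\R\to[0,\infty)$ be continuous with compact support, and let $F(t)=\int f(t-\sigma y)f(y)\ud y$. Let $I$ be a compact interval with $0<|I|<1$, and let $\cJ\subset\{0,1\}$. Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $\sigma=-1$, the set $I+\cJ$ is disjoint from its negative, and $\sum_{j\in\cJ}F(t+j)\geq1$ for $t\in I$;
\item $\sigma=1$ and $\sum_{j\in\cJ}F(t+j)\geq2$ for $t\in I$.
\end{enumerate}
Then for every $\epsilon>0$ and all large $N$ there is a set $A\subset\Z$ such that $|A|\leq(1+\epsilon)\norm f_1\sqrt N$, every point of $A/N$ lies within $\epsilon$ of the support of $f$, and every integer $n$ with $n/N\in I$ satisfies $n+jN\in A+\sigma A$ for some $j\in\cJ$.
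\end{proposition}

\begin{proof}
We may assume that $\epsilon$ is small, and it suffices to obtain the size bound with $O(\epsilon)$ in place of $\epsilon$.

\emph{Step 1: discretizing $f$.} Let $k=\lceil1/\epsilon\rceil$ and $w_i=w(\epsilon/4)^i$ for $i\in[k]$, where $w>0$ is small in terms of $f,I,\epsilon$. A \emph{cell of level $i$} is an interval $C=[aw_i,(a+1)w_i]$, with $a\in\Z$, on which $f$ is not identically zero. Give it the weight $\alpha_C=|C|\max_Cf/k$. For small $w$ we have $\sum_C\alpha_C\leq(1+\epsilon)\norm f_1$.

For each level we have $f/k\leq\sum_C\alpha_C1_C/|C|$, the sum being over cells of that level. Also, the image under $L$ of the uniform distribution on $C\times C'$ has density at most $1/\max(|C|,|C'|)$. Summing over ordered pairs of cells of different levels, we get
\[
(1-1/k)F\leq\sum_{(C,C')}\frac{\alpha_C\alpha_{C'}}{\max(|C|,|C'|)}\,1_{C+\sigma C'}.
\]
Let $\cP$ consist of those pairs in this sum for which $C+\sigma C'$ meets $I+\cJ$, where in case (b) we keep only one of $(C,C')$ and $(C',C)$. For small $w$ this is an oriented graph in case (a) as well, and for each pair in $\cP$ there is just one $j=j(C,C')\in\cJ$ such that $C+\sigma C'$ meets $I+j$. In both cases, therefore,
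\begin{equation}\label{fractional}
\sum_{(C,C')\in\cP}\frac{\alpha_C\alpha_{C'}}{\max(|C|,|C'|)}\,1_{C+\sigma C'}\big(t+j(C,C')\big)\geq1-\epsilon\qquad(t\in I).
\end{equation}

\emph{Step 2: dividing up the residue classes.} Apply Proposition \ref{matchings}. We may treat each residue class of $N$ modulo $M$ separately, so we fix $d\in\Z_M$ and assume that $N\equiv d$. Let $\cE=\bigsqcup_s\cE_s$. For an edge $e\in\cE$ lying in $X_C\times X_{C'}$, write $j_e=j(C,C')$, $J_e=C+\sigma C'$ and $w_e=\max(|C|,|C'|)$. We call the end of $e$ with the longer cell its \emph{leader}.

Choose distinct large primes $p_s$, for $s\in\Z_M$, not dividing $M$, and let $P=\prod_sp_s$. For $e\in\cE_s$ put
\[
n_e=\Big\lceil\frac{p_s}{(1-\epsilon)^2gw_e}\Big\rceil.
\]
If we take $n_e$ copies of $J_e-j_e$ for each $e\in\cE_s$, then by \eqref{fractional} every point of $I$ is covered at least $p_s$ times.

From such a collection we can extract $p_s$ disjoint covers of $I$. To do so, build them from left to right, always extending a cover whose current endpoint $t$ is smallest. At least $p_s$ intervals contain $t$ and extend beyond it, and each of the other covers has used at most one of these, namely its most recent interval. So one is still available.

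Index the covers by $\Z_{p_s}$, and let $Z_e$ be the set of indices of the covers that use $e$, enlarged if necessary to have size $\min(n_e,p_s)$. Then
\begin{equation}\label{share}
I\times\Z_{p_s}\subset\bigcup_{e\in\cE_s}(J_e-j_e)\times Z_e\qquad(s\in\Z_M).
\end{equation}

\emph{Step 3: defining $A$.} Let $R=14/(\epsilon w_k)$. For $x\in X_C$, let $H_x$ be the interval of integers $h$ such that $h/R$ is within $\epsilon|C|$ of $C$. Thus $|H_x|\leq(1+3\epsilon)R|C|$. Define the group
\[
\Gamma_x=\Z_{|H_x|}\times\prod_s\Z_{p_s}.
\]
For each $e\in\cE_s$ and $s'\neq s$, Proposition \ref{matchings}(ii) lets us choose an end $x(e,s')$ of $e$ outside $U_{s'}$. For each end $x$ of $e\in\cE_s$ we define a product set $T_{x,e}\subset\Gamma_x$ by specifying its factors.
\begin{itemize}
\item If $x$ is the leader of $e$, the first factor is $\Z_{|H_x|}$ and the factor indexed by $s$ is $\pm(Z_e+j_eN)$, the sign being the coefficient of the leader in $L$.
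\item If $x=x(e,s')$, the factor indexed by $s'$ is $\Z_{p_{s'}}$.
\item All other factors are $\{0\}$.
\end{itemize}
The sizes of these sets do not depend on $N$. If the $p_s$ are large enough, then for $e=(x,y)\in\cE_s$ we have
\[
|T_{x,e}||T_{y,e}|\leq(1+3\epsilon)Rw_e\cdot n_e\cdot P/p_s\leq(1+O(\epsilon))RP/g.
\]
Each $|T_{x,e}|$ either equals $1$ or tends to infinity with $\min_sp_s$. By the prime number theorem we can therefore choose numbers $\ell_{x,e}$ between $|T_{x,e}|$ and $(1+\epsilon)|T_{x,e}|$ that satisfy the hypotheses of Lemma \ref{switch}, with $K=(1+O(\epsilon))\sqrt{RP/g}$. Apply that lemma with $M'=MP$. Given a large $N$, choose $q\equiv1\pmod W$ so that
\begin{equation}\label{scale}
MPQ=(1+o(1))N/R,
\end{equation}
and fix surjections $\psi_{x,e}:\Z_{\ell_{x,e}}\to T_{x,e}$.

Define the \emph{state} of $(a,\pi)\in\Pi_x$ to be
\[
(h,v)=\sum_{e\ni x}\psi_{x,e}(a\bmod\ell_{x,e})\in\Gamma_x,
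\]
where we identify $h$ with its representative in $H_x$ and regard $v$ as an element of $\Z_P$. Let $\rho\in[0,MP)$ be the integer with $Q\rho\equiv u(x)\pmod M$ and $Q\rho\equiv v\pmod P$. We let $A$ be the set of all the integers
\begin{equation}\label{mark}
MPQ\,h+MP\,\pi+Q\rho
\end{equation}
obtained in this way. By \eqref{scale},
\[
|A|\leq|X|(Kq+O(1))\leq(1+O(\epsilon))\norm f_1\sqrt{gM}\sqrt{RP/g}\sqrt Q\leq(1+O(\epsilon))\norm f_1\sqrt N.
\]
The number \eqref{mark}, divided by $N$, is within $3/R+o(1)$ of $h/R$. For small $w$ it is therefore within $\epsilon$ of the support of $f$.

\emph{Step 4: finding representations.} Let $n/N\in I$ and $s=n\bmod M$. By \eqref{share} there is an edge $e=(x,y)\in\cE_s$ such that $n\bmod p_s\in Z_e$ and $n'=n+j_eN$ satisfies $n'/N\in J_e$. Take the family provided by Lemma \ref{switch} for $e$ and $z=n'(MP)^{-1}\in\Z_Q$. By parts (ii) and (iii) of that lemma, the pairs of states $\big((h_x,v_x),(h_y,v_y)\big)$ in this family run through all of
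\[
(\theta_x+T_{x,e})\times(\theta_y+T_{y,e}),
\]
where $\theta_x,\theta_y$ are the constant contributions of the other edges.

The coordinates of $\theta_x$ and $\theta_y$ indexed by $s$ are zero. Indeed, any other edge $e'$ through $x$ lies outside the matching $\cE_s$, and $x\neq x(e',s)$ since $x\in U_s$. The same applies to $y$.

Since $n'\bmod p_s\in Z_e+j_eN$, we can thus choose the leader's coordinate indexed by $s$ so that $L(v_x,v_y)\equiv n'\pmod{p_s}$. For each $s'\neq s$ we obtain the same congruence modulo $p_{s'}$ by choosing the corresponding coordinate of $x(e,s')$. This fixes $v_x,v_y$, and hence $\rho_x,\rho_y$. The leader's value of $h$ is still arbitrary, while that of the other end is fixed.

We also have $L(u(x),u(y))=s+j_ed\equiv n'\pmod M$. Working modulo $M$, $P$ and $Q$ in turn, we conclude that
\[
n'-MP\,L(\pi_x,\pi_y)-Q\,L(\rho_x,\rho_y)=MPQ\,h^*
\]
for an integer $h^*$. By Lemma \ref{switch}(i), $h^*$ does not depend on the remaining choice. It is now enough to arrange that $L(h_x,h_y)=h^*$.

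We have $|h^*-n'/(MPQ)|\leq6$, so $h^*/R$ is within $7/R\leq\epsilon w_e/2$ of $J_e$ for large $N$. The shorter cell of $e$ has length at most $\epsilon w_e/4$, so for the end that is not the leader, $h/R$ is within $\epsilon w_e/2$ of every point of its cell. Hence the value of $h$ required of the leader is such that $h/R$ is within $\epsilon w_e$ of the leader's cell. Every such value is available, and so $n'\in A+\sigma A$.
\end{proof}

The numerical bounds come from the next lemma. The lower bound is Leech's argument \cite{Leech}. The example has an atom, a feature also used by Chen and Gu \cite{CG} in their work on $\tau$.

\begin{lemma}\label{numerics}
We have $1.560<\tau\leq\tau_0<1.567$.
\end{lemma}

\begin{proof}
If $\mu*\tilde\mu\geq1$ on $[0,1]$, then $\mu*\tilde\mu$ is the sum of Lebesgue measure on $[-1,1]$ and a measure of mass $\norm\mu^2-2$. Its Fourier transform is non-negative, so $\norm\mu^2\geq2-2\theta^{-1}\sin\theta$ for all $\theta>0$. Taking $\theta=4.5$ gives $\tau^2>2.434>1.560^2$.

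For the upper bound, put $a=\pi/2-1$ and $\ell=2a+\pi/2$. Let $\phi(x)$ equal $\sin(x-a)$ on $[a,a+\pi/2]$, equal $1$ on $[a+\pi/2,\ell]$, and vanish elsewhere. Write $t_+=\max(t,0)$. Considering the ranges $[0,a]$, $[a,\ell-a]$ and $[\ell-a,\ell]$ separately, we find that
\[
\phi(t)+\int_0^{\ell-t}\phi(x)\ud x=1+(a-t)_+\qquad(0\leq t\leq\ell).
\]
The integral $\int_0^{\ell-t}\phi(x)(1-\phi(x+t))\ud x$ vanishes for $t\geq\pi/2$. For $t=\pi/2-w$ with $0\leq w\leq\pi/2$ it equals
\[
E(w)=\int_0^w\sin y\,\big(1-\cos(w-y)\big)\ud y=1-\cos w-\tfrac w2\sin w.
\]
Define $\chi(\pi/2-w)=\big(E(w)-(w-1)_+\big)_+$ for $0\leq w\leq\pi/2$, and let $\chi$ vanish elsewhere. Then
\[
\phi(t)+\chi(t)+\int\phi(x)\phi(x+t)\ud x\geq1\qquad(0\leq t\leq\ell).
\]
So the measure $\mu=\delta_0+(\phi+\chi)\ud x$, which is supported in $[0,\ell]$, satisfies $\mu*\tilde\mu\geq1$ on $[0,\ell]$.

On $[0,\pi/2]$ we have $E'(w)=\frac12(\sin w-w\cos w)\in[0,\frac12]$. Therefore
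\[
\int\chi\leq\int_0^1E(w)\ud w+E(1)^2=\big(1-\tfrac32\sin1+\tfrac12\cos1\big)+E(1)^2<0.008+0.04^2.
\]
Hence $\norm\mu=2+a+\int\chi<2.5804$, whereas $\sqrt\ell>1.6469$. Pushing $\mu$ forward under $x\mapsto x/\ell$ and dividing by $\sqrt\ell$, we obtain $\tau_0\leq\norm\mu/\sqrt\ell<1.567$.
\end{proof}

Short intervals can be covered cheaply. Given integers $0\leq n_0\leq n_1\leq N$, let $m=\lceil\sqrt{n_1-n_0+1}\,\rceil$. Take $0,\ldots,m-1$ together with the integers in $[n_0,n_1]$ congruent to $n_0$ or $n_1$ modulo $m$. These are $O(m)$ points of $[0,N]$, and every integer in $[n_0,n_1]$ is both a sum and a difference of two of them. We refer to adding these points as \emph{filling} the interval.

\begin{proof}[Proof of Theorems \ref{main} and \ref{sums}]
We begin with the lower bounds. If $A$ is a difference basis for $[N]$, let $f=\sqrt N\sum_{a\in A}1_{[a/N,(a+1)/N)}$. The autocorrelation of $f$ at $n/N$ is the number of representations of $n$ in $A-A$, and it is linear between consecutive such points. It is thus at least $1$ on $[0,1]$, so $|A|/\sqrt N=\norm f_1\geq\tau$.

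Next let $A_N\subset[0,N]$ be optimal rulers or optimal additive bases, and put $\mu_N=N^{-1/2}\sum_{a\in A_N}\delta_{a/N}$. Filling $[0,N]$ shows that these measures have bounded mass. Pass to a subsequence along which $\norm{\mu_N}$ tends to its lower limit and $\mu_N$ converges weakly to a measure $\mu$ on $[0,1]$. For rulers we have $\mu_N*\tilde\mu_N\geq N^{-1}\sum_{n\in[N]}\delta_{n/N}$, so $\mu*\tilde\mu\geq1$ on $[0,1]$ and $\norm\mu\geq\tau_0$. For additive bases, all but $O(\sqrt N)$ elements of $[N]$ have at least two ordered representations, so $\mu*\mu\geq2$ on $[0,1]$ and $\norm\mu\geq\tau_+$.

For the upper bounds, let $\mu$ be admissible in the definition of $\tau$, $\tau_0$ or $\tau_+$, and let $\delta>0$ be small. Let $f$ be the convolution of $\mu$ with a continuous probability density supported in $[-\delta,\delta]$. Then the inequality for $F$ in Proposition \ref{transfer} holds with $I=[2\delta,1-2\delta]$ and $\cJ=\{0\}$. If $f$ does not have compact support, multiply it by a continuous compactly supported function, with values in $[0,1+\delta]$, that equals $1+\delta$ on a sufficiently long interval. Since $f\in L^2$, the inequality persists. We now apply the proposition with $\epsilon=\delta$.

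For difference bases, it remains to fill two intervals of length $O(\delta N)$. For rulers we use $\lfloor N/(1+4\delta)\rfloor$ in place of $N$, so that the resulting set has diameter at most $N$. We translate it into $[0,N]$ and again fill two intervals of length $O(\delta N)$. For additive bases we translate the set by $\lceil2\delta N\rceil$ to make it non-negative, and fill an initial interval of length $O(\delta N)$. In each case we have used at most $\big((1+\delta)^2\norm\mu+O(\sqrt\delta)\big)\sqrt N$ points. Letting $\delta\to0$ and taking the infimum over $\mu$ proves the three limit formulae.

Lemma \ref{numerics} completes the proof of Theorem \ref{main}. Finally, since $\int_0^t(x(t-x))^{-1/2}\ud x=\pi$, the measure with density $\sqrt{2/(\pi x)}$ on $(0,1]$ is admissible for $\tau_+$. Its mass is $\sqrt{8/\pi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cyclic}]
The lower bound follows from $|A-A|\leq|A|^2$. For the upper bound, take a continuous compactly supported $f\geq1_{[0,1]}$ with $\norm f_1\leq1+\delta$. Let $\sigma=-1$, $I=[-\frac12+\delta,-\delta]$ and $\cJ=\{0,1\}$. Then $I+\cJ$ is disjoint from its negative, and $F(t)+F(t+1)\geq(1+t)-t=1$ on $I$. Proposition \ref{transfer} gives a set of size at most $(1+\delta)^2\sqrt N$ whose differences modulo $N$ include every $n$ with $n/N\in I\cup(-I)$. The remaining residues form two arcs of length $O(\delta N)$, which we fill with $O(\sqrt{\delta N})$ points.
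\end{proof}

\section{Remarks}\label{sec:remarks}

Our construction only overtakes Wichmann's at enormous lengths, since the modulus $P$ has a prime factor for every element of $\Z_M$. There is thus no conflict with the computations in \cite{Pegg}. It would be interesting to know roughly where the first better rulers appear.

Theorem \ref{main} can also be read as a statement about graceful graphs. A graph with $N$ edges is \emph{graceful} if its vertices can be given distinct labels in $\{0,\ldots,N\}$ so that the differences along the edges are exactly $1,\ldots,N$. The labels form a complete ruler, and conversely a complete ruler gives a graceful graph on choosing one pair for each distance. The largest number of edges in a graceful graph with $n$ vertices is therefore $(\tau_0^{-2}+o(1))n^2$, where $0.407<\tau_0^{-2}<0.411$.

What remains of these problems is analytic. The measure in Lemma \ref{numerics} was chosen so that it can be checked by hand, and we do not claim that it is the best known for the continuous problem. Any lower bound for the minimum-autocorrelation constant $\tau^{-2}$, as studied in \cite{BS,CG}, now gives a corresponding upper bound for $\Delta(N)$. Nor do we claim that $\sqrt{8/\pi}$ is the value of $\tau_+$. Finally, the two constants in Theorem \ref{main} differ by less than $0.007$. Are they equal?

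\end{document}
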